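\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\XX}{\mathbf{X}}
\newcommand{\ent}{\mathsf{s}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\wt}{\widetilde}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{Tr}

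\begin{document}

\title{THE SHARP YOUNG INEQUALITY FOR THE QUANTUM CONVOLUTION OF BOSONIC STATES, BY WAY OF THE NON-COMMUTATIVE CHAIN RULE}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X\boxplus_\lambda Y$ be the operator obtained by mixing two trace class operators on $L^2(\R^n)$ in a beam splitter or a two-mode amplifier and discarding one output. This operation is the quantum analog of convolution. De Palma, Trevisan, Giovannetti and Ambrosio conjectured that the best constant in the Young inequality $\|X\boxplus_\lambda Y\|_r\le C\|X\|_p\|Y\|_q$ for Schatten norms is determined by thermal Gaussian states. We prove this for all exponents and any number of modes. When $1/p+1/q=1+1/r$, the constant is exactly the classical one of Beckner and of Brascamp and Lieb. The entropy photon-number inequality follows as a limiting case, for the amplifier as well as for the beam splitter. We deduce these results from a non-commutative version of Lieb's theorem on multilinear Gaussian kernels. One step of the proof uses a version of the chain rule with which Carlen and Maas constructed a non-commutative Wasserstein metric.
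\end{abstract}

\tableofcontents

\section{Introduction}

Young's inequality bounds the $L^r$ norm of a convolution $f*g$ by a multiple of $\|f\|_p\|g\|_q$ when $1/p+1/q=1+1/r$. Beckner \cite{Be} and Brascamp and Lieb \cite{BL} showed that the best constant is found by testing on Gaussian functions. The exact value has many uses. For instance, Lieb \cite{L78} obtained Shannon's entropy power inequality from it by letting the three exponents tend to $1$. He later proved that Gaussian functions are optimal for a large class of multilinear forms with Gaussian kernels \cite{L90}.

In quantum optics, a probability density on the phase space $\R^{2n}$ is replaced by a state on $L^2(\R^n)$, that is, a positive operator of unit trace. The $L^p$ norms are replaced by the Schatten norms $\|X\|_p=(\tr|X|^p)^{1/p}$. Independent signals are added by a beam splitter of transmissivity $\lambda\in(0,1)$, or by an amplifier of gain $\lambda>1$. We write $X\boxplus_\lambda Y$ for the output produced by the inputs $X$ and $Y$. The role of the isotropic Gaussian densities is played by the thermal states.

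De Palma, Trevisan, Giovannetti and Ambrosio \cite{DTGA} conjectured that the supremum of
\begin{equation}\label{ratio}
\frac{\|X\boxplus_\lambda Y\|_r}{\|X\|_p\|Y\|_q}
\end{equation}
may be restricted to thermal states. In their survey of Gaussian optimizer problems, this \emph{sharp Young inequality for the beam splitter} stands at the top of the diagram of implications. Below it are the entropy photon-number inequality conjectured by Guha, Erkmen and Shapiro \cite{GES}, and the conjectures on norms and output entropies of phase-covariant Gaussian channels.

Much is now known about the lower part of the diagram. For phase-covariant channels, the minimal output entropy and the $1\to p$ norms were found in \cite{GHG,GHM}, the $p\to p$ norms in \cite{FL}, and $p\to q$ norms for one mode in \cite{DTG}. The entropy photon-number inequality for the beam splitter was recently proved, for inputs of finite energy, in \cite{OAI}. Beigi and Mehrabi \cite{BM} have transferred sharp inequalities from tensor powers of qubit channels to bosonic channels. Following work of Adesso \cite{A}, Gao and Adesso \cite{GA1,GA2} have shown that Gaussian inputs minimize the output R\'enyi entropies, of all orders at least $1$, of every Gaussian channel. Each of these results concerns either a single input, or the limit in which all exponents tend to $1$. As far as we know, the conjecture on \eqref{ratio} has remained open even for $n=1$.

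Here we prove it. We show in Theorem~\ref{young} that for all $1\le p,q,r<\infty$ and all $n$, the supremum of \eqref{ratio} is $C^n$, where
\begin{equation}\label{Cdef}
C=\sup_{E_1,E_2\ge0}\frac{\big((E_1+1)^p-E_1^p\big)^{1/p}\,\big((E_2+1)^q-E_2^q\big)^{1/q}}{\big((E+1)^r-E^r\big)^{1/r}}
\end{equation}
and
\begin{equation}\label{Eout}
E+\tfrac12=\lambda\big(E_1+\tfrac12\big)+|1-\lambda|\big(E_2+\tfrac12\big)\ .
\end{equation}
We evaluate $C$ when $1/p+1/q=1+1/r$, and find the classical sharp constant. Behind these results is Theorem~\ref{lieb}, which concerns the form $\tr[\Omega\,X_1\otimes\cdots\otimes X_k]$ for an arbitrary injective centered Gaussian state $\Omega$. If $1<p_j<\infty$ and $1/p_i+1/p_j>1$ for $i\ne j$, this form has exactly one positive maximizer subject to $\|X_j\|_{p_j}=1$, and the maximizer is Gaussian.

One step of our proof parallels a computation of Carlen and Maas \cite{CM}, whose work is mentioned in \cite{DTGA} as a possible route to these conjectures. They wrote the entropy dissipation along the Fermionic Mehler semigroup as a squared norm. To do this they used a chain rule in which $\nabla\rho$ is obtained from $\nabla\log\rho$ by a non-commutative multiplication by $\rho$, given by the logarithmic mean. They then took the resulting quadratic form as the inner product on the tangent space. We use the chain rule with $X^{p-1}$ in place of $\log\rho$, and with the derivation that rotates two copies of the system into each other, as in Mehler's formula. We do not need the associated distance. The chain rule turns rotation invariance into an identity between two squared norms, and the main work is to show that this identity forces both to vanish. The logarithmic mean enters again at that point.

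Several other ideas are borrowed. Rotating two copies of a maximizer is the method of Lieb \cite{L90} and Carlen \cite{C91}. Gour and Friedland \cite{GF} and Gour and Kemp \cite{GK} discovered that second order conditions for output entropies tensorize, although global optimality need not. Second variations are also used to identify a Gaussian optimizer in \cite{A}. The closest earlier work is \cite{OAI}. As we understand it, the proof there combines the second variation at an extremizer with an interpolation theorem for weighted quadratic forms, based on a Stieltjes representation in a conformal coordinate. That plan, and the limit $s\to1$ of the construction in Section~\ref{sec:tensor}, should be credited to that work. We use none of its results. Our contribution is the construction for exponents away from $1$, and a way to handle the interaction between the two inputs, which is absent in the entropic limit.

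The next section sets the classical and quantum problems side by side.

\section{The classical and quantum Young inequalities}

\subsection{The classical inequality}

Throughout, $\lambda>0$, $\lambda\ne1$, and $p'$ is the exponent dual to $p$. Let $f$ and $g$ be the densities of independent random vectors $\xi$ and $\eta$ in $\R^{2n}$, and let $f\boxplus_\lambda g$ be the density of $\sqrt\lambda\,\xi+\sqrt{|1-\lambda|}\,\eta$. For $1<p,q,r<\infty$ with $1/p+1/q=1+1/r$, the theorem of \cite{Be,BL} states that $\|f\boxplus_\lambda g\|_r\le K^n\|f\|_p\|g\|_q$, with the best constant
\begin{equation}\label{Kdef}
K=\frac{c_p\,c_q\,c_{r'}}{\lambda^{1/p'}\,|1-\lambda|^{1/q'}}\ ,\qquad c_p=\frac{p^{1/p}}{(p')^{1/p'}}\ .
\end{equation}

Lieb's argument for results of this type has two steps. First, the tensor product of two maximizers is a maximizer of the doubled problem, and all maximizers of the doubled problem are products. Second, the doubled problem is invariant under rotations that mix the two copies, and only Gaussians remain products under such rotations. The first step rests on Minkowski's inequality. It is not available for operators, since norms of completely positive maps are not multiplicative in general. We shall replace it by a statement about second variations.

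\subsection{Gaussian states}

Let $R_1,\dots,R_{2n}$ be the position and momentum operators on $L^2(\R^n)$, so that $[R_\mu,R_\nu]=i\sigma_{\mu\nu}I$ with $\sigma$ the standard symplectic matrix. Let $N$ be the number operator. For $u\in U(n)$, let $\Gamma(u)$ be its second quantization. The characteristic function of a trace class operator $X$ is $\chi_X(\xi)=\tr[Xe^{i\xi\cdot R}]$.

A state $\rho$ is \emph{Gaussian}, with mean $m$ and covariance $V$, if $\chi_\rho(\xi)=\exp(im\cdot\xi-\frac12\xi\cdot V\xi)$. It is \emph{centered} if $m=0$, and \emph{thermal} if in addition $V=(E+\frac12)I$ for some $E\ge0$. A thermal state is of the form $\omega_E^{\otimes n}$, where $\omega_E$ has eigenvalues $E^l/(E+1)^{l+1}$, $l\ge0$. Thus
\begin{equation}\label{thnorm}
\|\omega_E\|_p=\big((E+1)^p-E^p\big)^{-1/p}\ .
\end{equation}
We use the following standard facts; see \cite[Chapter 12]{H} for background.
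\begin{itemize}
\item[(G1)] Tensor products, marginals and normalized positive powers of Gaussian states are Gaussian. Taking powers preserves the mean and preserves the class of thermal states.
\item[(G2)] A Gaussian state satisfies $\tr[\rho e^{\kappa N}]<\infty$ for some $\kappa>0$. Hence $\rho\le ce^{-\kappa N}$ for some $c$.
\item[(G3)] If $\rho,\wt\rho$ are Gaussian, with covariances $V,\wt V$ and means $m,0$, then
$$\tr[\rho\wt\rho]=\det(V+\wt V)^{-1/2}\exp\big(-\tfrac12 m\cdot(V+\wt V)^{-1}m\big)\ .$$
\item[(G4)] Replacing $V$ by $V+\eps I$ gives an injective Gaussian state, which tends to the original one in trace norm as $\eps\downarrow0$.
\item[(G5)] A centered Gaussian state that commutes with every $\Gamma(u)$ is thermal.
\end{itemize}

We call an operator \emph{rapidly decreasing} if its matrix in the Hermite basis decays faster than any power of the indices. This class is stable under products, tensor products, partial traces, and multiplication by polynomials in the $R_\mu$. Traces of such products are absolutely convergent sums, so they are cyclic.

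\subsection{The quantum convolution and a multilinear problem}

There is a quantum channel $\mathcal B_\lambda$ from $2n$ modes to $n$ modes such that $X\boxplus_\lambda Y:=\mathcal B_\lambda(X\otimes Y)$ has the characteristic function
$$\chi_X(\sqrt\lambda\,\xi)\,\chi_Y(\sqrt{1-\lambda}\,\xi)\quad(\lambda<1)\ ,\qquad
\chi_X(\sqrt\lambda\,\xi)\,\chi_Y(\sqrt{\lambda-1}\,\bar\xi)\quad(\lambda>1)\ .$$
Here $\bar\xi$ is $\xi$ with the signs of its momentum components reversed. These are the beam splitter and the amplifier. They send $\omega_{E_1}^{\otimes n}\otimes\omega_{E_2}^{\otimes n}$ to $\omega_E^{\otimes n}$, with $E$ given by \eqref{Eout}. By \eqref{thnorm}, the supremum of \eqref{ratio} over thermal states is therefore $C^n$.

By duality, \eqref{ratio} is a question about a trilinear form, and it is no harder to allow $k\ge2$ variables. Let $\cH_j=L^2(\R^{n_j})$, let $\Omega$ be a positive multiple of a centered Gaussian state on $\cH_1\otimes\cdots\otimes\cH_k$, and set
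$$J(X_1,\dots,X_k)=\tr[\Omega\,X_1\otimes\cdots\otimes X_k]\ .$$
We wish to compute
\begin{equation}\label{problem}
\sup\big\{|J(X_1,\dots,X_k)|\ :\ \|X_j\|_{p_j}=1\ \text{for all } j\big\}\ .
\end{equation}
The polar decomposition and the Schwarz inequality give
$$|J(X_1,\dots,X_k)|^2\le J(|X_1|,\dots,|X_k|)\,J(|X_1^*|,\dots,|X_k^*|)\ .$$
Hence only positive operators need be considered. By a \emph{maximizer} we mean a $k$-tuple of positive operators at which \eqref{problem} is attained.

\section{The second variation at a maximizer and the chain rule}\label{sec:second}

In this section $\Omega$ is injective and $1<p_j<\infty$ for all $j$. We multiply $\Omega$ by a constant so that \eqref{problem} equals $1$.

\subsection{The Euler--Lagrange equation}

\begin{lemma}\label{EL}
A maximizer exists. For any maximizer $(X_1,\dots,X_k)$ and any bounded operator $A$ on $\cH_j$,
\begin{equation}\label{ELeq}
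J(X_1,\dots,X_{j-1},A,X_{j+1},\dots,X_k)=\tr[X_j^{p_j-1}A]\ .
\end{equation}
Each $X_j$ is injective, and $X_j^t$ is rapidly decreasing for every $t>0$.
\end{lemma}

\begin{proof}
The Schatten classes involved are reflexive, so a maximizing sequence of positive operators has a subsequence that converges weakly in each variable. The tensor products are bounded by $1$ in operator norm, and their matrix elements converge. Since $\Omega$ is trace class, the values of $J$ converge, and the limit is a maximizer.

The left side of \eqref{ELeq} is $\tr[Y_jA]$ for a positive trace class operator $Y_j$. Maximality in the $j$th variable gives $\|Y_j\|_{p_j'}=1=\tr[Y_jX_j]$. By the case of equality in H\"older's inequality, $Y_j=X_j^{p_j-1}$. Since $\Omega$ is injective, $\ip{v,Y_jv}>0$ for $v\ne0$, so $X_j$ is injective.

Since $X_i\le I$ for all $i$, the operator $Y_j$ is dominated by the $j$th marginal of $\Omega$. By (G2), $X_j^{p_j-1}\le ce^{-\kappa N}$. A bound of the same form holds for $X_j^t$. This follows from the L\"owner--Heinz inequality if $t\le p_j-1$, and from $X_j\le I$ otherwise. The matrix elements of a positive operator with such a bound decay exponentially.
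\end{proof}

\subsection{The Hessian as an inner product}

For $x,y>0$ let
$$h_p(x,y)=\frac{x^{p-1}-y^{p-1}}{x-y}\ ,\qquad \frac1{\Lambda(x,y)}=\frac{\log x-\log y}{x-y}=\int_0^1\frac{\dd t}{(1-t)x+ty}\ .$$
Here and below, quotients are extended by continuity. The function $\Lambda$ is the logarithmic mean.

Let $X>0$ be such that all $X^t$, $t>0$, are rapidly decreasing. Let $x_l$ be its eigenvalues, and write $A_{lm}$ for matrix elements in an orthonormal eigenbasis of $X$. The eigenvectors are Schwartz functions. If $L$ is a polynomial in the $R_\mu$, then $[L,X^t]_{lm}=L_{lm}(x_m^t-x_l^t)$. This gives the chain rule
\begin{equation}\label{chain}
[L,X^{p-1}]_{lm}=h_p(x_l,x_m)\,[L,X]_{lm}\ ,
\end{equation}
and therefore
\begin{equation}\label{square}
\tr\big[[L,X]^*[L,X^{p-1}]\big]=\sum_{l,m}h_p(x_l,x_m)\,\big|[L,X]_{lm}\big|^2\ .
\end{equation}
As $p\to1$, the weight $h_p/(p-1)$ tends to $1/\Lambda$. In this limit \eqref{chain} and \eqref{square} are the analogs, for the derivation $[L,\cdot\,]$, of the division by $\rho$ and of the dissipation formula in \cite{CM}. As in that paper, we use the right side of \eqref{square} to measure tangent vectors.

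\begin{definition}
Fix a maximizer, and take matrix elements on $\cH_j$ in an eigenbasis of $X_j$, with eigenvalues $x_l$. Let $\cT_j$ be the space of Hilbert--Schmidt operators $\delta$ on $\cH_j$ such that
$$\tr[X_j^{p_j-1}\delta]=0\qquad\text{and}\qquad\ip{\delta,\delta}_j:=\sum_{l,m}h_{p_j}(x_l,x_m)|\delta_{lm}|^2<\infty\ .$$
Let $\cF_j\subset\cT_j$ consist of the operators with finitely many non-zero entries, and let $\cK_j$ be the completion of $\cF_j$ for $\ip{\cdot,\cdot}_j$. Let $a_j$ be the self-adjoint operator on $\cK_j$ that multiplies $\delta_{lm}$ by $\frac12\log(x_l/x_m)$.
\end{definition}

The trace condition involves only diagonal entries, on which $a_j$ vanishes. Thus functions of $a_j$ preserve $\cF_j$, and $\cK_j$ has an orthonormal basis of eigenvectors of $a_j$ that belong to $\cF_j$. Any $\delta\in\cT_j$ can be approximated by elements of $\cF_j$ both in the Hilbert--Schmidt norm and in the norm of $\cK_j$: truncate the matrix and correct one diagonal entry. In particular $\cT_j\subset\cK_j$.

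For $i\ne j$, let $J_{ij}(A,B)$ be the value of $J$ with $A$ in place $i$, $B$ in place $j$, and the maximizer in the remaining places. On $\cT_1\oplus\cdots\oplus\cT_k$, define the Hermitian form
\begin{equation}\label{hess}
\ip{\delta,\eps}=\sum_j\ip{\delta_j,\eps_j}_j-\sum_{i\ne j}J_{ij}(\delta_i^*,\eps_j)\ .
\end{equation}

\begin{lemma}\label{pos}
The form \eqref{hess} is positive semidefinite, and $\ip{\delta^*,\delta^*}=\ip{\delta,\delta}$.
\end{lemma}

\begin{proof}
Let the $\delta_j\in\cF_j$ be self-adjoint. Each acts in a finite dimensional subspace that is invariant under $X_j$ and on which $X_j$ is invertible. The usual expansion of a trace function of a matrix gives
$$\|X_j+t\delta_j\|_{p_j}=1+\tfrac12t^2\ip{\delta_j,\delta_j}_j+O(t^3)\ .$$
By \eqref{ELeq},
$$J(X_1+t\delta_1,\dots,X_k+t\delta_k)=1+\tfrac12t^2\sum_{i\ne j}J_{ij}(\delta_i,\delta_j)+O(t^3)\ .$$
Maximality implies $\ip{\delta,\delta}\ge0$. The form is real on pairs of self-adjoint tuples $\delta,\eps$, so that $\ip{\delta\pm i\eps,\delta\pm i\eps}=\ip{\delta,\delta}+\ip{\eps,\eps}$. Both claims follow for finite matrices, and then in general by approximation.
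\end{proof}

Let $\cK$ be the Hilbert space obtained from \eqref{hess} by dividing out the null vectors and completing, and denote its norm by $\|\cdot\|$. On each summand the form agrees with $\ip{\cdot,\cdot}_j$. Hence \emph{each $\cK_j$ is a closed subspace of $\cK$}, and the cross terms $J_{ij}$ are recorded in the relative position of these subspaces. A function of $a_j$ will be regarded as an operator on $\cK$ that vanishes on $\cK_j^\perp$.

Maximality bounds the cross terms from above. The positivity of $\Omega$ bounds them from below, and to express this we define
\begin{equation}\label{PQ}
\begin{gathered}
d_p(a)=\frac{\sinh((p-1)a)}{\sinh(pa)}\ ,\qquad P_p(a)=e^ad_p(a)\ ,\qquad Q_p(a)=e^{-a}d_p(a)\ ,\\
f_p(a)=\frac{P_p(a)+Q_p(a)}2=\frac12\Big(1+\frac{\sinh((p-2)a)}{\sinh(pa)}\Big)\ .
\end{gathered}
\end{equation}
The function $f_p$ is continuous and positive and tends to $\frac12$ at infinity, so $1/f_p$ is bounded.

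\begin{lemma}\label{lower}
On $\cK$ we have
\begin{equation}\label{config}
\sum_jP_{p_j}(a_j)\le I\qquad\text{and}\qquad\sum_jQ_{p_j}(a_j)\le I\ .
\end{equation}
Moreover, if $\delta_j\in\cT_j$ are not all zero, then
\begin{equation}\label{strict}
\Big\|\sum_j\delta_j\Big\|^2<\sum_j\ip{\delta_j,f_{p_j}(a_j)^{-1}\delta_j}\ .
\end{equation}
\end{lemma}

\begin{proof}
We abbreviate $P_{p_j}(a_j)$ to $P_j$, and likewise for $Q$ and $f$. Let
$$T(\delta)=\sum_jX_1\otimes\cdots\otimes\delta_j\otimes\cdots\otimes X_k\ .$$
For $\delta_j\in\cF_j$, the operator $B=\sum_jX_1^{1/2}\otimes\cdots\otimes X_j^{-1/2}\delta_j\otimes\cdots\otimes X_k^{1/2}$ is bounded, and $T(\delta)=(X_1\otimes\cdots\otimes X_k)^{1/2}B$. Since $X_j\le I$, \eqref{ELeq} gives
$$\|T(\delta)\Omega^{1/2}\|_2^2\le\tr[\Omega B^*B]=\sum_j\tr[X_j^{p_j-1}\delta_j^*X_j^{-1}\delta_j]+\sum_{i\ne j}J_{ij}(\delta_i^*,\delta_j)\ .$$
Add this to \eqref{hess}, and use the identity
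$$h_p(x,y)+\frac{y^{p-1}}x=\frac{x^p-y^p}{x(x-y)}=\frac{h_p(x,y)}{P_p(a)}\ ,\qquad a=\frac12\log\frac xy\ .$$
The result is
\begin{equation}\label{Pbound}
\Big\|\sum_j\delta_j\Big\|^2+\|T(\delta)\Omega^{1/2}\|_2^2\le\sum_j\ip{\delta_j,P_j^{-1}\delta_j}\ .
\end{equation}
Taking adjoints reverses the sign of $a_j$. By Lemma~\ref{pos}, we therefore also have
\begin{equation}\label{Qbound}
\Big\|\sum_j\delta_j\Big\|^2\le\sum_j\ip{\delta_j,Q_j^{-1}\delta_j}\ .
\end{equation}
For $\zeta\in\cK$, \eqref{Pbound} implies
$$\sum_j\big(2\operatorname{Re}\ip{\zeta,\delta_j}-\ip{\delta_j,P_j^{-1}\delta_j}\big)\le\|\zeta\|^2\ .$$
The supremum of the left side over $\delta_j\in\cF_j$ is $\sum_j\ip{\zeta,P_j\zeta}$. The same argument applies to $Q_j$, and \eqref{config} follows.

Next put $\delta_j^+=P_jf_j^{-1}\delta_j$ and $\delta_j^-=Q_jf_j^{-1}\delta_j$, so that $\delta_j=\frac12(\delta_j^++\delta_j^-)$. Apply \eqref{Pbound} to $\delta^+$ and \eqref{Qbound} to $\delta^-$. By convexity of the squared norm,
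$$\Big\|\sum_j\delta_j\Big\|^2+\frac12\|T(\delta^+)\Omega^{1/2}\|_2^2\le\sum_j\ip{\delta_j,f_j^{-1}\delta_j}\ .$$
Since $0<P_p/f_p<2$, this extends by approximation to $\delta_j\in\cT_j$. If \eqref{strict} fails, then $T(\delta^+)=0$, because $\Omega^{1/2}$ has dense range. Multiply $T(\delta^+)$ by $\bigotimes_{i\ne j}X_i^{p_i-1}$ and take the trace over these factors. What remains is $\delta_j^+$. Hence $\delta_j^+=0$, and so $\delta_j=0$, for every $j$.
\end{proof}

\subsection{Rotating two maximizers}

Let $(\wt X_1,\dots,\wt X_k)$ be a second maximizer, possibly equal to the first. We mark the objects attached to it with a tilde, and put $\XX_j=X_j\otimes\wt X_j$. On $\cH_j\otimes\cH_j$ let
$$L_j=\sum_{\mu,\nu}\sigma_{\mu\nu}R_\mu\otimes R_\nu\ .$$
Then $[L_j,R_\mu\otimes I]=iI\otimes R_\mu$ and $[L_j,I\otimes R_\mu]=-iR_\mu\otimes I$. Thus $\sum_jL_j$ generates the rotations
\begin{equation}\label{rot}
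(\xi,\eta)\mapsto(\xi\cos t+\eta\sin t,\ \eta\cos t-\xi\sin t)
\end{equation}
of the arguments of the characteristic function. These leave $\chi_\Omega(\xi)\chi_\Omega(\eta)$ invariant, so $\sum_jL_j$ commutes with $\Omega\otimes\Omega$.

Let $R_\mu^\circ=R_\mu-\tr[X_j^{p_j}R_\mu]$ and $\wt R_\mu^\circ=R_\mu-\tr[\wt X_j^{p_j}R_\mu]$. Put $L_j^\circ=\sum\sigma_{\mu\nu}R_\mu^\circ\otimes\wt R_\nu^\circ$ and
\begin{equation}\label{ydef}
y_j=[L_j^\circ,\XX_j]=\sum_{\mu,\nu}\sigma_{\mu\nu}\big(R_\mu^\circ X_j\otimes\wt R_\nu^\circ\wt X_j-X_jR_\mu^\circ\otimes\wt X_j\wt R_\nu^\circ\big)\ .
\end{equation}
Our goal is to show that $y_j=0$. Define
\begin{equation}\label{Psi}
e_p(a)=\frac{\sinh((p-1)a)}{\sinh a}\ ,\qquad
\frac1{\Psi_p(a,\wt a)}=1+\frac{e_p(a+\wt a)}{e_p(a)\,e_p(\wt a)}\ .
\end{equation}
We write $\Psi_{p_j}(a_j,\wt a_j)$ for this function of the commuting operators $a_j\otimes I$ and $I\otimes\wt a_j$ on $\cK_j\otimes\wt\cK_j$.

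\begin{lemma}\label{null}
Each $y_j$ lies in the algebraic tensor product of $\cT_j$ and $\wt\cT_j$. In $\cK\otimes\wt\cK$ we have
\begin{equation}\label{nulleq}
\Big\|\sum_jy_j\Big\|^2=\sum_j\ip{y_j,\Psi_{p_j}(a_j,\wt a_j)^{-1}y_j}\ .
\end{equation}
\end{lemma}

\begin{proof}
The operator $R_\mu^\circ X_j$ is Hilbert--Schmidt and satisfies the trace condition. For $0<x,y\le1$ we have $h_p(x,y)\le y^{p-2}$ if $p\le2$, and $h_p(x,y)\le p-1$ if $p\ge2$. The squared norm of $R_\mu^\circ X_j$ in $\cK_j$ is accordingly at most $\tr[X_j^{p_j}(R_\mu^\circ)^2]$ or $(p_j-1)\tr[X_j^2(R_\mu^\circ)^2]$. Both are finite by Lemma~\ref{EL}. So $R_\mu^\circ X_j$ and its adjoint lie in $\cT_j$, which proves the first claim.

Let $\mathbf J_{ji}=J_{ji}\otimes\wt J_{ji}$ be the cross terms of the doubled problem. The commutator of $\sum_iL_i$ with $y_j^*\otimes\bigotimes_{i\ne j}\XX_i$ has zero trace against $\Omega\otimes\Omega$. By the product rule and \eqref{ELeq}, this says that
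\begin{equation}\label{ward}
\tr\big[y_j^*\,[L_j,\XX_j^{p_j-1}]\big]=\sum_{i\ne j}\mathbf J_{ji}\big(y_j^*,[L_i,\XX_i]\big)\ .
\end{equation}

We may replace each $L_i$ by $L_i^\circ$ in \eqref{ward}. Indeed, $[L_i-L_i^\circ,\XX_i^t]$ has the form $A\otimes\wt X_i^t+X_i^t\otimes\wt A$. Such terms contribute nothing to either side, since $J_{ji}(\delta,X_i)=\tr[X_j^{p_j-1}\delta]=0$ for $\delta\in\cT_j$, and likewise in the second copy.

After this replacement, the right side of \eqref{ward} is $\sum_{i\ne j}\ip{y_j,y_i}$, because the minus sign in \eqref{hess} occurs once in each copy. To the left side we apply \eqref{square}. We have $h_p(x,y)=(xy)^{(p-2)/2}e_p(a)$ with $a=\frac12\log(x/y)$, and so
$$h_p(x\wt x,y\wt y)=h_p(x,y)\,h_p(\wt x,\wt y)\,\big(\Psi_p(a,\wt a)^{-1}-1\big)\ .$$
The left side is therefore $\ip{y_j,\Psi_{p_j}(a_j,\wt a_j)^{-1}y_j}-\|y_j\|^2$. Now sum over $j$.
\end{proof}

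\section{A tensorization theorem for the Hessian}\label{sec:tensor}

We shall show that \eqref{config} alone makes the left side of \eqref{nulleq} at most the right side, for arbitrary $y_j$, and that equality is very restrictive. The method is to compare $\Psi_p$ with an operator mean of the four quantities $P_p(a)$, $Q_p(a)$, $P_p(\wt a)$ and $Q_p(\wt a)$.

\subsection{Admissible weights}

Let $(v_\alpha)_{\alpha\in\cI_0}$ be an orthonormal basis of a Hilbert space, and let $(v_\alpha)_{\alpha\in\cI_1}$ be any further family of vectors in it.

\begin{definition}
A function $w:\cI_0\sqcup\cI_1\to(0,\infty)$ is \emph{admissible} if
$$\sum_{\alpha\in\cI_1}w(\alpha)|\ip{v_\alpha,\zeta}|^2\le\sum_{\alpha\in\cI_0}w(\alpha)|\ip{v_\alpha,\zeta}|^2$$
for every finite linear combination $\zeta$ of the basis vectors.
\end{definition}

Positive linear combinations of admissible weights are admissible. The next lemma is a form of the superadditivity of parallel sums and Schur complements \cite{AT,KA}. We include the short proof.

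\begin{lemma}\label{closure}
(i) Let $(w_t)$ be a measurable family of admissible weights and $\kappa$ a positive measure. If $1/w:=\int w_t^{-1}\dd\kappa(t)$ is finite and positive, then $w$ is admissible.

(ii) If $u_1,u_2,u_3$ are admissible, so is
$$w=u_1+u_2-\frac{(u_1-u_2)^2}{u_1+u_2+u_3}\ .$$
\end{lemma}

\begin{proof}
(i) Obtain $\zeta_t$ by multiplying the coordinates of $\zeta$ by $w/w_t$. Then $\zeta=\int\zeta_t\dd\kappa(t)$. By the Schwarz inequality,
$$w(\alpha)|\ip{v_\alpha,\zeta}|^2\le\int w_t(\alpha)|\ip{v_\alpha,\zeta_t}|^2\dd\kappa(t)$$
for all $\alpha$, and there is equality for $\alpha\in\cI_0$. Sum over $\cI_1$ and use the admissibility of $w_t$.

(ii) For $z,z_1\in\C$ we have
$$w|z|^2\le u_1|z+z_1|^2+u_2|z-z_1|^2+u_3|z_1|^2\ ,$$
with equality for $z_1=z(u_2-u_1)/(u_1+u_2+u_3)$. Obtain $\zeta_1$ by multiplying the coordinates of $\zeta$ by this factor. Take $z=\ip{v_\alpha,\zeta}$ and $z_1=\ip{v_\alpha,\zeta_1}$, and sum as before.
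\end{proof}

\subsection{A formula for $\Psi_p$ and the logarithmic mean}

Along with $f_p=\frac12(P_p+Q_p)$, we use
$$g_p=\tfrac12(P_p-Q_p)\ ,\qquad\beta_p=P_pQ_p=d_p^2=f_p^2-g_p^2\ .$$
The functions $f_p$ and $\beta_p$ are even. For $a\ne0$,
\begin{equation}\label{coth}
\frac1{g_p(a)}=\coth a+\coth((p-1)a)\ ,\qquad\frac{f_p(a)}{g_p(a)}=\coth a\ .
\end{equation}
In particular, $g_p$ is odd and strictly increasing.

The function $\psi(t)=t\coth t$ is strictly increasing and strictly convex on $(0,\infty)$, and
$$a\frac{\mathrm d}{\mathrm da}\log\frac{\sinh(ua)}{\sinh(va)}=\psi(ua)-\psi(va)\qquad(u,v>0)\ .$$
Together with \eqref{PQ}, this yields the following facts on the half-line $a>0$.
\begin{itemize}
\item[(M1)] $\beta_p$ has negative derivative.
\item[(M2)] $f_p$ has positive derivative if $p<2$, and is non-increasing if $p\ge2$.
\item[(M3)] $d_p/d_s$ has positive derivative if $p<s$.
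\end{itemize}

Write $f,g,\beta$ for the values at $a$, and $\wt f,\wt g,\wt\beta$ for those at $\wt a$. The addition formula for $\sinh$ gives
$$\frac{e_p(a+\wt a)}{e_p(a)e_p(\wt a)}=\frac{\coth((p-1)a)+\coth((p-1)\wt a)}{\coth a+\coth\wt a}\ .$$
By \eqref{coth} and continuity, it follows that for $|a|\ne|\wt a|$,
\begin{equation}\label{chord}
\Psi_p(a,\wt a)=\frac{f\wt g+\wt fg}{g+\wt g}=\frac12\Big[f+\wt f-(g-\wt g)^2\,\frac{f-\wt f}{g^2-\wt g^2}\Big]\ ,
\end{equation}
and that $\Psi_p(a,a)=f_p(a)$. If $p\ge2$, then \eqref{chord} and (M2) show that
\begin{equation}\label{large}
\Psi_p(a,\wt a)\ge\tfrac12(f+\wt f)\ .
\end{equation}
If $p<2$ and $a\ne\wt a$, we substitute $g^2=f^2-\beta$ and obtain
\begin{equation}\label{schur}
\Psi_p(a,\wt a)=\frac12\Big[f+\wt f-\frac{(g-\wt g)^2}{f+\wt f+G_p(a,\wt a)}\Big]\ ,\qquad G_p(a,\wt a):=\frac{\wt\beta-\beta}{f-\wt f}>0\ .
\end{equation}
For $a=-\wt a$, the quotient defining $G_p$ is read as a ratio of derivatives.

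Formula \eqref{schur} has the shape of Lemma~\ref{closure}(ii), so it remains to deal with $G_p$. Fix $s\in(1,2)$. By Proposition~\ref{thorin} in the Appendix, $1-2f_s=\varphi(\beta_s)$, where
$$\varphi'(\beta)=\int_{[0,1]}\frac{\dd\kappa(t)}{(1-t)\beta+t}$$
for a non-zero finite positive measure $\kappa$. Averaging $\varphi'$ over the interval between $\beta_s(a)$ and $\beta_s(\wt a)$, we find
\begin{equation}\label{Glog}
\frac2{G_s(a,\wt a)}=\int_{[0,1]}\frac{\dd\kappa(t)}{\Lambda\big((1-t)\beta_s(a)+t,\ (1-t)\beta_s(\wt a)+t\big)}\ .
\end{equation}
Thus $G_s$ is a parallel sum of logarithmic means. To make this expression homogeneous, we use the mean
$$\fm(P,Q)=\frac{P^s-Q^s}{P^{s-1}-Q^{s-1}}\ ,$$
which satisfies $\fm(P_s(a),Q_s(a))=1$ for all $a$.

\begin{definition}\label{Mdef}
For positive numbers $P,Q,\wt P,\wt Q$ let
$$w_t=(1-t)\frac{PQ}{\fm(P,Q)}+t\,\fm(P,Q)\ ,\qquad f=\frac{P+Q}2\ ,\qquad g=\frac{P-Q}2\ ,$$
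and define $\wt w_t,\wt f,\wt g$ in the same way. Define functions $\cG$ and $\cM$ of $(P,Q,\wt P,\wt Q)$ by
$$\frac2{\cG}=\int_{[0,1]}\frac{\dd\kappa(t)}{\Lambda(w_t,\wt w_t)}\ ,\qquad
\cM=\frac12\Big[f+\wt f-\frac{(g-\wt g)^2}{f+\wt f+\cG}\Big]\ .$$
Let $\cM_p(a,\wt a)$ be the value of $\cM$ at $(P_p(a),Q_p(a),P_p(\wt a),Q_p(\wt a))$.
\end{definition}

\begin{lemma}\label{Madm}
If $P,Q,\wt P,\wt Q$ are admissible weights, then so is $\cM(P,Q,\wt P,\wt Q)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{mean} in the Appendix, both $1/\fm$ and $\fm/(PQ)$ have the form $\int((1-t)P+tQ)^{-1}\dd\mu(t)$ with $\mu\ge0$. Lemma~\ref{closure}(i) shows that $\fm$ and $PQ/\fm$ are admissible, and hence so are $w_t$ and $\wt w_t$. Two more applications of the same statement show that $\Lambda(w_t,\wt w_t)$ and $\cG$ are admissible. Finally, apply Lemma~\ref{closure}(ii) with $u_1=\frac12(P+\wt Q)$, $u_2=\frac12(Q+\wt P)$ and $u_3=\cG$.
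\end{proof}

By construction $\cM_s=\Psi_s$. For other exponents the difference has a definite sign.

\begin{lemma}\label{compare}
We have $\cM_p(a,a)=\Psi_p(a,a)$ for all $p>1$. If $a\ne\wt a$, then $\cM_p(a,\wt a)>\Psi_p(a,\wt a)$ for $p<s$, and $\cM_p(a,\wt a)<\Psi_p(a,\wt a)$ for $p>s$.
\end{lemma}

\begin{proof}
For $a=\wt a$ both sides equal $f_p(a)$. Let $a\ne\wt a$, so that $g\ne\wt g$. Then $\cM_p<\frac12(f+\wt f)$, and \eqref{large} settles the case $p\ge2$.

Let $p<2$. By \eqref{schur}, we must compare $\cG$ with $G_p$. Put $c=d_p(a)/d_s(a)$ and $\wt c=d_p(\wt a)/d_s(\wt a)$. Then $(P_p(a),Q_p(a))=c\,(P_s(a),Q_s(a))$, so $w_t=c\,((1-t)\beta_s(a)+t)$. Since $\Lambda$ is increasing and homogeneous, \eqref{Glog} gives
\begin{equation}\label{sandwich}
\min(c,\wt c)\,G_s\le\cG\le\max(c,\wt c)\,G_s\ .
\end{equation}
We claim that whenever $1<p<s<2$,
\begin{equation}\label{Gcomp}
G_p<\min(c,\wt c)\,G_s\ .
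\end{equation}
By symmetry, assume $|a|\ge|\wt a|$. If $|a|>|\wt a|$, then $c>\wt c$ by (M3). By (M1) and (M2),
$$G_p=\frac{\wt c^{\,2}\beta_s(\wt a)-c^2\beta_s(a)}{c\,f_s(a)-\wt c\,f_s(\wt a)}
<\frac{\wt c^{\,2}\big(\beta_s(\wt a)-\beta_s(a)\big)}{\wt c\,\big(f_s(a)-f_s(\wt a)\big)}=\wt c\,G_s\ .$$
If $|a|=|\wt a|>0$, let a dot denote the derivative at $|a|$. Since $\dot c>0$,
$$G_p=\frac{-c^2\dot\beta_s-2c\dot c\beta_s}{c\dot f_s+\dot cf_s}<c\,\frac{-\dot\beta_s}{\dot f_s}=c\,G_s\ .$$
This proves \eqref{Gcomp}, and with \eqref{sandwich} it gives $G_p<\cG$ for $p<s$. For $s<p<2$, apply \eqref{Gcomp} with $p$ and $s$ interchanged. This gives $\max(c,\wt c)G_s<G_p$, and hence $\cG<G_p$.
\end{proof}

\subsection{Tensorization}

We now impose the condition
\begin{equation}\label{range}
1<p_j<\infty\ \text{ for all } j\ ,\qquad\frac1{p_i}+\frac1{p_j}>1\ \text{ for all } i\ne j\ .
\end{equation}

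\begin{theorem}\label{tensor}
Assume \eqref{range}. Let $\cK_1,\dots,\cK_k$ be closed subspaces of a Hilbert space $\cK$. Let $a_j$ be self-adjoint operators on $\cK_j$, each with an orthonormal eigenbasis, such that \eqref{config} holds. Let $\wt\cK,\wt\cK_j,\wt a_j$ be a second such system with the same exponents. Then for all $y_j\in\cK_j\otimes\wt\cK_j$,
\begin{equation}\label{tensoreq}
\Big\|\sum_jy_j\Big\|^2\le\sum_j\ip{y_j,\Psi_{p_j}(a_j,\wt a_j)^{-1}y_j}\ .
\end{equation}
If equality holds, then each $y_j$ lies in the closed span of the product eigenvectors whose two eigenvalues are equal.
\end{theorem}

\begin{proof}
Let $p_k$ be the largest exponent. By \eqref{range}, $p_j<2$ and $p_j<p_k'$ for $j<k$. In Definition~\ref{Mdef} we choose $s$ with
$$\max_{j<k}p_j<s<\min(2,p_k')\ .$$
We shall move the $k$th terms of \eqref{config} to the right side. Put $b=(1-p)a$ and $\wt b=(1-p)\wt a$. Then
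\begin{equation}\label{dual}
1-P_p(a)=P_{p'}(b)\ ,\quad1-Q_p(a)=Q_{p'}(b)\ ,\quad1-\Psi_p(a,\wt a)=\Psi_{p'}(b,\wt b)\ .
\end{equation}
The first two identities follow from $\sinh(u+v)=e^{\pm u}\sinh v+e^{\mp v}\sinh u$, and the third from $e_{p'}(b)=1/e_p(a)$.

Extend an eigenbasis of $a_k$ to an orthonormal basis of $\cK$, and do the same in $\wt\cK$. Let $\cI_0$ index the product basis of $\cK\otimes\wt\cK$. Let $\cI_1$ index the disjoint union, over $j<k$, of the product eigenbases of $\cK_j\otimes\wt\cK_j$.

Define a weight $P$ as follows. On $\cI_0$, it is the eigenvalue of $(I-P_{p_k}(a_k))\otimes I$, which lies in $(0,1]$ by \eqref{dual}. On the $j$th part of $\cI_1$, it is the eigenvalue of $P_{p_j}(a_j)\otimes I$. If $\wt\Pi_j$ is the projection onto $\wt\cK_j$, then by \eqref{config},
$$\sum_{j<k}P_{p_j}(a_j)\otimes\wt\Pi_j\le\sum_{j<k}P_{p_j}(a_j)\otimes I\le\big(I-P_{p_k}(a_k)\big)\otimes I\ .$$
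Thus $P$ is admissible. We define $Q$ in the same way, and $\wt P,\wt Q$ by using the second factor. By Lemma~\ref{Madm}, $\cM(P,Q,\wt P,\wt Q)$ is admissible. It is at most the average of its four arguments, hence at most $1$.

Define $\Phi_j=\cM_{p_j}$ for $j<k$, and
$$\Phi_k(a,\wt a)=1-\cM_{p_k'}\big((1-p_k)a,(1-p_k)\wt a\big)\ .$$
On the basis vectors in $\cK_k\otimes\wt\cK_k$, the weight $\cM$ equals $1-\Phi_k$, by \eqref{dual}. On the other basis vectors it is at most $1$. Admissibility therefore implies
$$\sum_{j=1}^k\Phi_j(a_j,\wt a_j)\le I\ ,$$
where the $j$th term is extended by zero on the complement of $\cK_j\otimes\wt\cK_j$. By Lemma~\ref{compare} and \eqref{dual}, $\Phi_j\ge\Psi_{p_j}>0$ for every $j$, with strict inequality where $a\ne\wt a$.

With $\zeta=\sum_jy_j$, the Schwarz inequality gives
$$\|\zeta\|^4=\Big|\sum_j\ip{\zeta,y_j}\Big|^2\le\sum_j\ip{\zeta,\Phi_j\zeta}\ \sum_j\ip{y_j,\Phi_j^{-1}y_j}\le\|\zeta\|^2\sum_j\ip{y_j,\Phi_j^{-1}y_j}\ .$$
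Both assertions follow.
\end{proof}

\section{Gaussian maximizers and the sharp Young inequality}

\subsection{Multilinear Gaussian kernels}

The pieces can now be put together.

\begin{theorem}\label{lieb}
Let $\Omega$ be an injective centered Gaussian state on $\cH_1\otimes\cdots\otimes\cH_k$, and assume \eqref{range}. Then \eqref{problem} has exactly one maximizer $(X_1,\dots,X_k)$, and each $X_j$ is a multiple of a centered Gaussian state.
\end{theorem}

\begin{proof}
A maximizer exists by Lemma~\ref{EL}. Take any two maximizers, and define $y_j$ by \eqref{ydef}. Theorem~\ref{tensor} applies by Lemma~\ref{lower}, and Lemma~\ref{null} says that equality holds in \eqref{tensoreq}. Hence each $y_j$ is supported where $a=\wt a$. Since $\Psi_p(a,a)=f_p(a)$, \eqref{nulleq} becomes
\begin{equation}\label{diag}
\Big\|\sum_jy_j\Big\|^2=\sum_j\ip{y_j,(f_{p_j}(a_j)^{-1}\otimes I)y_j}\ .
\end{equation}
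The second factors in \eqref{ydef}, for all $j$ together, span a finite dimensional subspace of $\wt\cK$. Let $(v_l)$ be an orthonormal basis of it, and write $y_j=\sum_l\delta_{j,l}\otimes v_l$ with $\delta_{j,l}\in\cT_j$. Then \eqref{diag} reads
$$\sum_l\Big\|\sum_j\delta_{j,l}\Big\|^2=\sum_l\sum_j\ip{\delta_{j,l},f_{p_j}(a_j)^{-1}\delta_{j,l}}\ .$$
By \eqref{strict}, every $\delta_{j,l}$ is zero. Thus $y_j=0$.

Fix $j$, and consider the states $\rho=X_j^{p_j}$ and $\wt\rho=\wt X_j^{p_j}$. By the chain rule, $y_j=0$ implies $[L_j^\circ,\rho\otimes\wt\rho]=0$. The functions $\chi(\xi)=\tr[\rho e^{i\xi\cdot R^\circ}]$ and $\wt\chi(\eta)=\tr[\wt\rho e^{i\eta\cdot\wt R^\circ}]$ are smooth, and their product is annihilated by the generator of \eqref{rot}. That is,
$$\wt\chi(\eta)\ \eta\cdot\nabla\chi(\xi)=\chi(\xi)\ \xi\cdot\nabla\wt\chi(\eta)\ .$$
Differentiating at $\eta=0$ gives $\nabla\chi(\xi)=-\chi(\xi)\wt V\xi$, where $\wt V$ is the covariance of $\wt\rho$. So $\rho$ is Gaussian with covariance $\wt V$.

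By (G1), each $X_j$ is a multiple of a Gaussian state. Translating the means to zero preserves the norms. By (G3), it strictly increases $J$ unless the means are already zero. So every maximizer is centered. The states $\rho$ and $\wt\rho$ are then centered Gaussian states with the same covariance, and $X_j=\wt X_j$.
\end{proof}

The value of the supremum behaves well under limits, and this lets us relax the hypotheses.

\begin{corollary}\label{closed}
Let $\Omega$ be any centered Gaussian state. Let $1\le p_j<\infty$, with $1/p_i+1/p_j\ge1$ for $i\ne j$. Then \eqref{problem} may be restricted to multiples of centered Gaussian states.

Suppose in addition that $n_j=n$ for all $j$, and that $\Omega$ commutes with $\Gamma(u_1)\otimes\cdots\otimes\Gamma(u_k)$ for all $u\in U(n)$, where each $u_j$ is $u$ or $\bar u$ in a fixed pattern. Then \eqref{problem} may be restricted to multiples of thermal states.
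\end{corollary}

\begin{proof}
Under the hypotheses of Theorem~\ref{lieb}, the first claim has been proved. The second follows from (G5), because the unique maximizer inherits the symmetry of $\Omega$.

In general, put $\theta_j=1/p_j$. The quantity \eqref{problem} is the supremum of $\tr[\Omega\,\rho_1^{\theta_1}\otimes\cdots\otimes\rho_k^{\theta_k}]$ over all states $\rho_j$. By (G1), the restricted suprema are obtained by taking the $\rho_j$ centered Gaussian or thermal. For every state $\rho$,
$$\|\rho^\theta-\rho^{\vartheta}\|_\infty\le\sup_{0\le x\le1}|x^\theta-x^{\vartheta}|\ .$$
All three suprema are therefore continuous in $\theta\in(0,1]^k$ and in $\Omega$, for the trace norm. Now replace $\theta_j$ by $(1-\eps)\theta_j+\frac34\eps$, and add $\eps I$ to the covariance of $\Omega$. The latter change preserves the symmetry. By (G4), Theorem~\ref{lieb} applies for $0<\eps<1$, and we let $\eps\downarrow0$.
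\end{proof}

\subsection{Young's inequality}

\begin{theorem}[Sharp Young inequality]\label{young}
Let $1\le p,q,r<\infty$, and let $C$ be given by \eqref{Cdef}. For every $n$, the supremum of \eqref{ratio} over non-zero trace class operators $X,Y$ on $L^2(\R^n)$ equals the supremum over thermal states, which is $C^n$. It is finite if and only if $1/p+1/q\ge1+1/r$.
\end{theorem}

\begin{proof}
The quotient in \eqref{Cdef} is bounded above and below by constant multiples of
$$(1+E_1)^{1/p'}(1+E_2)^{1/q'}(1+E_1+E_2)^{-1/r'}\ .$$
So $C<\infty$ exactly when $1/p+1/q\ge1+1/r$. It remains to show, in this case, that \eqref{ratio} is at most $C^n$. If $r=1$, then $p=q=1$ and $C=1$, and the bound holds because channels contract the trace norm.

Let $r>1$, and put $(p_1,p_2,p_3)=(p,q,r')$. Then $\sum_j1/p_j\ge2$, so $1/p_i+1/p_j\ge1$ for $i\ne j$. For $0<z<1$ let $\phi=\sum_{\mathbf m}z^{|\mathbf m|}v_{\mathbf m}\otimes v_{\mathbf m}$, where $(v_{\mathbf m})$ is the Hermite basis. Up to normalization this is a two-mode squeezed vacuum, a centered Gaussian vector. It is invariant under $\Gamma(\bar u)\otimes\Gamma(u)$.

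Take two copies of $|\phi\rangle\langle\phi|$ and apply $\mathcal B_\lambda$ to their second halves. The result is a multiple $\Omega$ of a centered Gaussian state on three copies of $L^2(\R^n)$. With transposes taken in the Hermite basis, it satisfies
\begin{equation}\label{choi}
\tr[\Omega\,X^T\otimes Y^T\otimes Z]=\tr\big[Z\,(z^NXz^N\boxplus_\lambda z^NYz^N)\big]\ .
\end{equation}
By the definition of $\mathcal B_\lambda$, the operator $\Omega$ commutes with $\Gamma(\bar u)\otimes\Gamma(\bar u)\otimes\Gamma(u)$ if $\lambda<1$, and with $\Gamma(\bar u)\otimes\Gamma(u)\otimes\Gamma(u)$ if $\lambda>1$.

If $X$ is thermal, then $X^T=X$, and $z^NXz^N$ is a multiple of a thermal state with $\|z^NXz^N\|_p\le\|X\|_p$. Hence for thermal $X,Y,Z$, H\"older's inequality bounds \eqref{choi} by
$$C^n\|X\|_p\|Y\|_q\|Z\|_{r'}\ .$$
By Corollary~\ref{closed}, the modulus of \eqref{choi} satisfies the same bound for all $X,Y,Z$. Taking the supremum over $Z$,
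$$\|z^NXz^N\boxplus_\lambda z^NYz^N\|_r\le C^n\|X\|_p\|Y\|_q\ .$$
As $z\uparrow1$, the two inputs converge to $X$ and $Y$ in trace norm, and the theorem follows.
\end{proof}

\subsection{The constant in the scale invariant case}

For the exponents of the classical inequality, the supremum \eqref{Cdef} can be evaluated.

\begin{theorem}\label{critical}
Let $1<p,q,r<\infty$ with $1/p+1/q=1+1/r$. Then $C=K$, where $K$ is the classical constant \eqref{Kdef}. Thus
$$\|X\boxplus_\lambda Y\|_r\le\bigg(\frac{c_p\,c_q\,c_{r'}}{\lambda^{1/p'}\,|1-\lambda|^{1/q'}}\bigg)^n\|X\|_p\|Y\|_q\ ,$$
and the constant cannot be improved.
\end{theorem}

\begin{proof}
Put $(p_1,p_2,p_3)=(p,q,r')$ and $(\lambda_1,\lambda_2,\lambda_3)=(\lambda,|1-\lambda|,1)$. Then $\sum_j1/p_j'=1$, and $\sum_j\epsilon_j\lambda_j=0$ for suitable signs $\epsilon_j$. By \eqref{thnorm},
\begin{equation}\label{mp}
\|\omega_E\|_p=p^{-1/p}\,m_p(E)^{-1/p'}\ ,\qquad m_p(E):=\Big(\int_{-1/2}^{1/2}(E+\tfrac12+t)^{p-1}\dd t\Big)^{1/(p-1)}\ .
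\end{equation}
We have $\tr[\omega_E\omega_{E_3}]=(1+E+E_3)^{-1}$, and $\omega_E^{r-1}$ is a multiple of a thermal state. By H\"older's inequality and its case of equality,
$$C=\sup_{E_1,E_2,E_3\ge0}\frac{\prod_j\|\omega_{E_j}\|_{p_j}^{-1}}{\sum_j\lambda_j(E_j+\frac12)}\ ,\qquad\text{while}\qquad K=\prod_j\frac{p_j^{1/p_j}}{(\lambda_jp_j')^{1/p_j'}}\ .$$
Taking $E_j=T/(\lambda_jp_j')$ and letting $T\to\infty$ shows that $C\ge K$.

Both expressions are symmetric in the three indices. For the converse we may therefore relabel so that $p_3$ is the largest exponent, and we may take $\epsilon_3=-1$. Given $E_1$ and $E_2$, there is then a number $F$ such that
$$\lambda_3(F+\tfrac12+t)=\sum_{j=1,2}\lambda_j(E_j+\tfrac12+\epsilon_jt)\qquad\text{for all } |t|\le\tfrac12\ .$$
Taking $t=-\frac12$ shows that $F\ge0$. The denominator in the formula for $C$ equals $\lambda_3/\tr[\omega_F\omega_{E_3}]$. By H\"older's inequality, the quotient is at most
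\begin{equation}\label{reduced}
\lambda_3^{-1}\,\|\omega_F\|_{p_3'}\,\|\omega_{E_1}\|_{p_1}^{-1}\,\|\omega_{E_2}\|_{p_2}^{-1}\ .
\end{equation}

Let $s=\min(2,p_3')$, so that $p_1,p_2\le s$. We use the monotonicity of $m_p$ in $p$, the reverse Minkowski inequality for the exponent $s-1\le1$, and the arithmetic-geometric mean inequality with the weights $p_3/p_j'$. These give
$$\lambda_3m_{p_3'}(F)\ge\lambda_3m_s(F)\ge\sum_{j=1,2}\lambda_jm_{p_j}(E_j)\ge\prod_{j=1,2}\Big(\frac{\lambda_jp_j'\,m_{p_j}(E_j)}{p_3}\Big)^{p_3/p_j'}\ .$$
Inserting this and \eqref{mp} in \eqref{reduced}, we find that the factors $m_{p_j}(E_j)$ cancel and that \eqref{reduced} is at most $K$.
\end{proof}

\subsection{The entropy photon-number inequality}

As in \cite{L78}, an entropy inequality results when the exponents tend to $1$. Let $S(\rho)=-\tr[\rho\log\rho]$ and
$$\ent(E)=S(\omega_E)=(E+1)\log(E+1)-E\log E\ .$$
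For $\lambda<1$ and inputs of finite energy, the next statement is the theorem of \cite{OAI}. The derivation below also covers the amplifier, and needs no assumption on the energy.

\begin{corollary}\label{epni}
Let $\rho_1,\rho_2$ be states on $L^2(\R^n)$ with $S(\rho_j)=n\,\ent(E_j)<\infty$. Then $S(\rho_1\boxplus_\lambda\rho_2)\ge n\,\ent(E)$, with $E$ given by \eqref{Eout}.
\end{corollary}

\begin{proof}
Define $\Theta$ on $[0,\infty)^2$ by $\Theta(\ent(E_1),\ent(E_2))=\ent(E)$. It is continuous, and its partial derivatives are positive in the interior. We first show that it is convex. Let $(\lambda_1,\lambda_2)=(\lambda,|1-\lambda|)$ and
$$\ell(E)=-\frac{\ent'(E)}{\ent''(E)}=\frac{E(E+1)}{\Lambda(E,E+1)}\ .$$
Along a straight line in the interior we have $\ddot E_j=\dot E_j^2/\ell(E_j)$, and hence
$$\ddot\Theta=\ent'(E)\bigg[\sum_j\frac{\lambda_j\dot E_j^2}{\ell(E_j)}-\frac{\big(\sum_j\lambda_j\dot E_j\big)^2}{\ell(E)}\bigg]\ .$$
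The function $xy/\Lambda(x,y)=\int_0^1((1-t)/x+t/y)^{-1}\dd t$ is symmetric, concave and homogeneous. The pair $(E,E+1)$ is $\lambda_1(E_1,E_1+1)$ plus $\lambda_2$ times either $(E_2,E_2+1)$ or $(E_2+1,E_2)$. Thus $\ell(E)\ge\sum_j\lambda_j\ell(E_j)$, and $\ddot\Theta\ge0$ by the Schwarz inequality.

Let $S_p(\rho)=-p'\log\|\rho\|_p$, which increases to $S(\rho)$ as $p\downarrow1$. For thermal states the convergence is uniform in $E$. Indeed, by \eqref{mp}, $S_p(\omega_E)=(p-1)^{-1}\log p+\log m_p(E)$. The difference between $\log m_p(E)$ and its limit is continuous in $E$, vanishes at infinity, and decreases to zero as $p\downarrow1$, so Dini's theorem applies.

Given $\alpha_1,\alpha_2>0$, apply Theorem~\ref{young} with $1/r'=\eps$, $1/p'=\eps\alpha_1$ and $1/q'=\eps\alpha_2$. Take logarithms, divide by $\eps$, and let $\eps\downarrow0$. This yields
$$S(\rho_1\boxplus_\lambda\rho_2)-\sum_j\alpha_jS(\rho_j)\ge n\inf_{x_1,x_2\ge0}\Big[\Theta(x_1,x_2)-\sum_j\alpha_jx_j\Big]\ .$$
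Since $\Theta$ is the supremum of its tangent planes at interior points, the claim follows.
\end{proof}

\begin{remark}
Two questions are left open. The condition $1/p_i+1/p_j\ge1$ covers every case in which Young's inequality holds, but Lieb's theorem for positive Gaussian kernels needs no such condition. We used it only to find one exponent $s$ that separates $p_1,\dots,p_{k-1}$ from $p_k'$, and we do not know whether it can be dropped from Corollary~\ref{closed}.

Also, Theorem~\ref{young} is obtained by a limit in which the uniqueness in Theorem~\ref{lieb} is lost. It would be interesting to know whether every case of equality in Young's inequality is Gaussian.
\end{remark}

\appendix
\section{Some Stieltjes functions}

A \emph{Stieltjes function} is a function on $(0,\infty)$ of the form
$$\psi(z)=\int_{[0,1]}\frac{\dd\mu(t)}{(1-t)z+t}$$
with $\mu$ a finite positive measure. It follows from this formula that $\lim_{z\to\infty}\psi(z)=\mu(\{1\})$, and that $(\psi(z_0)-\psi(z))/(z-z_0)$ is again a Stieltjes function for each $z_0>0$.

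We use the following theorem \cite[Theorems 6.2 and 7.3]{SSV}. For $\varphi:(0,\infty)\to(0,\infty)$, these three statements are equivalent:
\begin{itemize}
\item[(a)] $\varphi$ extends holomorphically to $\C\setminus(-\infty,0]$, with $\operatorname{Im}\varphi\ge0$ in the upper half-plane;
\item[(b)] $\varphi(z)/z$ is a Stieltjes function;
\item[(c)] $1/\varphi$ is a Stieltjes function.
\end{itemize}
Such a $\varphi$ is called a \emph{complete Bernstein function}. We also use the elementary formula
\begin{equation}\label{power}
\frac{x^c-y^c}{x-y}=\frac{\sin\pi c}\pi\int_0^\infty\frac{t^c\dd t}{(t+x)(t+y)}\ ,\qquad0<c<1\ .
\end{equation}
Throughout this appendix, $1<s<2$.

\begin{lemma}\label{mean}
Each of $1/\fm(P,Q)$ and $\fm(P,Q)/(PQ)$ has the form $\int_{[0,1]}((1-t)P+tQ)^{-1}\dd\mu(t)$ for a finite positive measure $\mu$.
\end{lemma}

\begin{proof}
We have $\fm(z,1)=z+(z-1)/(z^{s-1}-1)$. By \eqref{power} and (c), this is a complete Bernstein function. The claim follows from (b), (c) and homogeneity.
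\end{proof}

\begin{proposition}\label{thorin}
There is a function $\varphi$ on $(0,\infty)$ such that $1-2f_s(a)=\varphi(\beta_s(a))$ for all $a\in\R$, and $\varphi'$ is a non-zero Stieltjes function.
\end{proposition}

\begin{proof}
Put $\theta=1/s\in(\frac12,1)$ and $v=sa$. For $0<c<1$ and $w\in\Pi:=\C\setminus(-\infty,-1]$, let
$$F_c(w)=\frac{\sin\pi c}\pi\int_0^\infty\frac{t^c\dd t}{t^2+2tw+1}\ .$$
By \eqref{power} and analytic continuation, $F_c(\cosh v)=\sinh(cv)/\sinh v$ for $|\operatorname{Im}v|<\pi$. The imaginary parts of $w$ and $F_c(w)$ have opposite signs and vanish together. On $(-1,\infty)$, the function $F_c$ decreases from $\infty$ to $0$ with non-zero derivative. By \eqref{PQ},
$$d_s(a)=F_{1-\theta}(\cosh v)\ ,\qquad1-2f_s(a)=F_{2\theta-1}(\cosh v)\ .$$

\emph{Step 1: construction of $\varphi$.} Let $c=1-\theta<\frac12$ and $D=\{w\in\Pi:\operatorname{Re}F_c(w)>0\}$. We claim that $F_c$ is a proper map from $D$ to the right half-plane. Let $w_l\in D$ have no limit point in $\Pi$, and write $w_l=\cosh v_l$ with $\operatorname{Re}v_l\ge0$ and $|\operatorname{Im}v_l|<\pi$. Along a subsequence, one of three things happens. If $\operatorname{Re}v_l\to\infty$, then $F_c(w_l)\to0$. If $v_l\to\pm i\pi$, then $|F_c(w_l)|\to\infty$. If $v_l\to u\pm i\pi$ with $u>0$, then
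$$\operatorname{Re}F_c(w_l)\to-\frac{\sinh(cu)\cos(\pi c)}{\sinh u}<0\ ,$$
which is impossible in $D$. So the values $F_c(w_l)$ cannot stay in a compact subset of the open right half-plane, and the claim follows.

A proper holomorphic map to a connected domain takes every value equally often, counted with multiplicity. Here each positive value is taken exactly once, so $F_c$ has a holomorphic inverse $W$ on the right half-plane. Define
$$\varphi(\beta)=F_{2\theta-1}\big(W(\sqrt\beta)\big)\ ,\qquad\beta\in\C\setminus(-\infty,0]\ .$$
Then $\varphi(\beta_s(a))=1-2f_s(a)$, and $\varphi$ is positive and strictly increasing on $(0,\infty)$. Both $W$ and $F_{2\theta-1}$ reverse the sign of the imaginary part. By (a), $\varphi$ is a complete Bernstein function, and so is $\gamma(\beta):=\beta+\varphi(\beta)$.

\emph{Step 2: a differential equation.} For $v>0$, the values of $\beta=\beta_s(a)$, $\gamma=\gamma(\beta)$ and $g=g_s(a)$ are
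$$\beta=\frac{\sinh^2((1-\theta)v)}{\sinh^2v}\ ,\qquad\gamma=\frac{\sinh^2(\theta v)}{\sinh^2v}\ ,\qquad g=\frac{\sinh(\theta v)\sinh((1-\theta)v)}{\sinh v}\ .$$
The addition formulas give
$$2g\coth(\theta v)=1+\beta-\gamma\ ,\quad2g\coth((1-\theta)v)=1-\beta+\gamma\ ,\quad2g\coth v=1-\beta-\gamma\ .$$
With $\beta_0=(1-\theta)^2$ and $\gamma_0=\gamma(\beta_0)=\theta^2$, it follows that
\begin{align*}
g\,\frac{\mathrm d}{\mathrm dv}\log\beta&=(2-\theta)(\gamma-\gamma_0)+\theta(\beta-\beta_0)\ ,\\
g\,\frac{\mathrm d}{\mathrm dv}\log\gamma&=(1-\theta)(\gamma-\gamma_0)+(1+\theta)(\beta-\beta_0)\ .
\end{align*}
Put $\Delta=(\gamma-\gamma_0)/(\beta-\beta_0)$. Dividing the second equation by the first, we obtain
$$\frac{\beta\gamma'(\beta)}{\gamma}=\frac{(1-\theta)\Delta+1+\theta}{(2-\theta)\Delta+\theta}=\frac1{2-\theta}\Big[1-\theta+\frac2{(2-\theta)\Delta+\theta}\Big]\ .$$
Equivalently,
\begin{equation}\label{ode}
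(2-\theta)\,\beta\gamma'(\beta)=(1-\theta)\gamma(\beta)+\frac2{\psi(\beta)}\ ,
\end{equation}
where
$$\psi(\beta):=(2-\theta)\gamma_0\,\frac{1/\gamma_0-1/\gamma(\beta)}{\beta-\beta_0}+\frac\theta{\gamma(\beta)}\ .$$

\emph{Step 3: conclusion.} By (c), $1/\gamma$ is a Stieltjes function. Hence so is $\psi$, and $1/\psi$ is a complete Bernstein function. We derived \eqref{ode} for $0<\beta<\beta_0$, and by analyticity it holds for all $\beta>0$. Thus $\beta\gamma'(\beta)$ is a complete Bernstein function. By (b), $\gamma'$ is a Stieltjes function. Since $\gamma'=1+\varphi'\ge1$, its measure has an atom of mass at least $1$ at $t=1$. Removing unit mass from this atom shows that $\varphi'$ is a Stieltjes function. It is non-zero because $\varphi$ is strictly increasing.
\end{proof}

\end{document}
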